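\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\D{\mathbb D}\def\A{\mathbb A}
\def\CP{\mathbb{CP}}\def\cD{\mathcal D}\def\cS{\mathcal S}\def\cM{\mathcal M}\def\cK{\mathcal K}
\def\rd{\mathrm d}\def\inn{\mathrm{in}}\def\out{\mathrm{out}}
\DeclareMathOperator{\Sing}{Sing}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\ind}{ind}

\title{On singular fillings of subcritical contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

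\begin{document}
\begin{abstract}
We study exact fillings with normal isolated complex analytic singularities of the standard contact sphere and, more generally, of subcritically fillable contact manifolds. We prove that every singular point of such a filling lies on an analytic subvariety of more than half the dimension whose link has infinite order in the homology of the link of the point. Nothing is assumed about smoothability or discrepancies. It follows that a normal Stein space with isolated singularities bounded by the standard sphere is smooth if and only if its odd Betti numbers vanish. It also follows that no link of a singular point which is a rational homology sphere is a contact hypersurface in $\C^n$.
\end{abstract}
\maketitle

\section{Introduction}
By the theorem of Eliashberg, Floer and McDuff \cite{McDuff}, a smooth exact filling of $(S^{2n-1},\xi_{\rm std})$, $n\ge3$, is diffeomorphic to a ball. The fillings provided by complex geometry are not smooth a priori. They are normal Stein spaces with isolated singularities, and one would like to know whether the contact boundary rules the singularities out.

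For a small neighborhood of one point, this is the question of Seidel and McLean, modeled on Mumford's theorem \cite{Mumford}. McLean \cite{McLean} showed that a standard link forces the minimal discrepancy to be that of a smooth point. This gives smoothness for $n=3$, and for all $n$ under a conjecture of Shokurov; see \cite{dFT,Landi} for later work. In a general Stein space the links of the singular points are unknown, so McLean's theorem gives no information. Fang, Huang, Yin and Zhou \cite[\S4]{FHYZ} proved smoothness when all singularities are complete intersections, and proposed a conjectural generalization. A general singularity has no Milnor fiber to put in its place, and a resolution is not exact. In this note we treat arbitrary normal isolated singularities, in all dimensions.

Throughout, $P$ is a connected Liouville domain of dimension $2n-2\ge2$ and $\D$ is the closed unit disk. The contact manifolds $\partial(P\times\D)$ include the standard sphere and the boundary of every subcritical Weinstein domain \cite[\S14.4]{CE}.

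\begin{definition}\label{def:filling}
A \emph{singular filling} of $\partial(P\times\D)$ is a compact space $W$ with a finite set $\Sing$ of interior points, subject to the following conditions.
\begin{enumerate}
\item $W\setminus\Sing$ is a connected $2n$-manifold with a Liouville form $\lambda$ and with convex boundary $\partial(P\times\D)$.
\item Each point of $\Sing$ has a neighborhood identified with a neighborhood of $0$ in a normal analytic set $V\subset\C^N$ which is smooth away from $0$. There $\lambda$ is the restriction of a smooth primitive of a K\"ahler form defined near $0\in\C^N$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:main}
Let $W$ be a singular filling of $\partial(P\times\D)$, and let $q\in\Sing$ have local model $(V,0)$ and link $Y$. Then one of the following holds.
\begin{enumerate}
\item $V$ is smooth at $0$.
\item There is an irreducible analytic germ $A\subset(V,0)$ of dimension $c$, with $n/2<c<n$, whose link has infinite order in $H_{2c-1}(Y;\Z)$.
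\end{enumerate}
In particular, $V$ is smooth at $0$ if $b_{2j}(Y)=0$ for $0<2j<n$.
\end{theorem}

\begin{remark}
No condition is imposed on the other singular points. The second alternative cannot be removed: Example \ref{ex:sharp} realizes it for all $c$ and $n$ with $n/2<c<n$. We do not know whether it can occur when the boundary is the standard sphere. For that boundary the smoothness problem is therefore reduced to the second alternative, but it is not solved in full.
\end{remark}

The method comes from Zhou's work on intersection forms \cite[\S4]{Zhou}. There one has a family of curves passing once, algebraically, through each point of a filling. An intersection number is exhibited as one boundary component of a one-dimensional moduli space built from this family, and is then read off from the other components. We apply this with a singular point in the place of an intersection point. Our curves are the usual lines $\{p\}\times\C$ of \cite{McDuff,OV}. We glue them to a small family of holomorphic disks near $q$, exactly one of which is centered at $q$, and require the glued curve to pass through $q$ at a marked point that slides from the disk to the line. With the marked point on the disk, the boundary count is $1$. With the marked point on the line, it is an intersection number with the link of the variety swept out by the disks. If this link is torsion whenever the variety has dimension less than $n$, the disks must sweep out $V$ with degree one. They then define automorphisms of $V$ that move $0$.

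Disks transverse to an exceptional divisor were used in \cite{McLean}, where the discrepancies control the dimensions of moduli spaces. We have no such control, and curves through singular points may move in families of excess dimension. We therefore count only curves that avoid the singular points, apart from one prescribed passage, and show that their limits have codimension two. This rests on an analytic version of the theorem of Grinberg--Kazhdan and Drinfeld \cite{GK,Drinfeld} on spaces of arcs; see also \cite{KN}. Virtual techniques are not needed.

\subsection{Stein spaces bounded by the standard sphere}
By a \emph{normal Stein domain} we mean a compact connected set $W=\{\phi\le0\}$ in a normal complex space with isolated singularities, where $\phi$ is smooth and strictly plurisubharmonic, and $\partial W$ is a regular level set containing no singular point.

\begin{theorem}\label{thm:stein}
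Let $W$ be a normal Stein domain of dimension $n\ge3$ whose boundary is contactomorphic to $(S^{2n-1},\xi_{\rm std})$. The following are equivalent.
\begin{enumerate}
\item $W$ is smooth, and hence diffeomorphic to a ball.
\item $b_{2j+1}(W)=0$ for $3\le2j+1\le n$.
\item Each singular point is a complete intersection, or has a link with $b_{2j}=0$ for $0<2j<n$.
\end{enumerate}
\end{theorem}

Thus $W$ is smooth if it is contractible, or if it is a rational homology manifold. The question of Seidel and McLean is the special case in which $W$ is a cone.

\subsection{Obstructions to contact embeddings of links}
Mark and Tosun \cite{MT} showed that positively oriented Brieskorn homology spheres are not contact hypersurfaces in $\C^2$. In higher dimensions, Oancea and Viterbo \cite[\S6]{OV} obstructed embeddings of links of hypersurface singularities using the Milnor fiber. The next result does not require a smoothing.

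\begin{theorem}\label{thm:emb}
Let $(Y,\xi)$ be the link of a normal isolated singular point of dimension $n\ge2$, and suppose that $b_{2j}(Y)=0$ for $0<2j<n$. Then $(Y,\xi)$ has no exact contact embedding into $\widehat P\times\C$, and in particular no subcritical filling. If also $b_1(Y)=0$, for instance if $Y$ is a rational homology sphere, then it is not a contact hypersurface in $\widehat P\times\C$.
\end{theorem}

\subsection*{Organization of the paper}
The curves are set up in \S\ref{s2}, and their limits through singular points are studied in \S\ref{s3}. Theorem \ref{thm:main} is proved in \S\ref{s4}. The applications and the example are in \S\ref{s5}.

\section{Preliminaries on singular fillings and holomorphic curves}\label{s2}

\subsection{The completion and its resolution}
Fix $W$ and $q$. Let $X$ be the completion of $W$ and put $X^\circ=X\setminus\Sing$. Let $r$ be the radial coordinate on $\widehat P$, let $P_R=\{r\le R\}$, and let $f$ be the coordinate on $\C$. After rescaling $r$ and $f$, there is a compact set $K\supset W$ with
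$$X\setminus K=(\widehat P\times\C)\setminus(P_1\times\{|f|\le\epsilon\}).$$
Here $\lambda=\lambda_P+\kappa\lambda_\C$ for a constant $\kappa>0$. The number $\epsilon$ can be taken as small as we wish, and is fixed in Lemma \ref{lem:line}.

Choose a compatible almost complex structure $J$ on $X^\circ$ which is the given complex structure near $\Sing$ and is $J_P\oplus i$ outside $K$. We take $J_P$ of contact type on $\{r\ge1\}$, so that $r$ is subharmonic along holomorphic curves there. Let $\chi:X\to\C$ be zero on $K$ and equal to $\vartheta(|f|)f$ outside $K$, where $0\le\vartheta\le1$ is a cutoff function that vanishes on $[0,\epsilon]$ and equals $1$ on $[2\epsilon,\infty)$.

We take each local model $V$ closed in a small ball, identify it with a subset of $K$, and write $V^*=V\setminus\{0\}$. By \cite{Hironaka} there is an ideal $I=(g_1,\dots,g_m)$ with zero set $\{0\}$ whose blow-up $\widetilde V\subset V\times\CP^{m-1}$ is smooth, with $I\mathcal O_{\widetilde V}=\mathcal O(-\sum\mu_iE_i)$ and $E=\bigcup E_i$ a simple normal crossing divisor. Together these give $\pi:\widetilde X\to X$, and $\pi^*\lambda$ is smooth.

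A \emph{curve} is a map $u=\pi\circ\tilde u$, where $\tilde u$ is a $J$-holomorphic map of class $W^{3,2}$ from a compact connected bordered surface to $\widetilde X$ and $u$ sends the boundary to $X^\circ$. Near a point of the finite set $u^{-1}(\Sing)$, it is a holomorphic map to $V\subset\C^N$. Conversely, every non-constant holomorphic map to $V$ lifts to $\widetilde V$. We put
$$\ord_zu=\min_k\ord_z(g_k\circ u)=\sum_i\mu_i\,(E_i\cdot\tilde u)_z .$$
For the point $q$ we number the divisors so that $\mu:=\mu_1$ is the smallest weight. A curve is \emph{clean} if it avoids $\Sing$. It is \emph{marked at $y$} if $u^{-1}(\Sing)=\{y\}$, $u(y)=q$ and $\ord_yu=\mu$. In the latter case $\tilde u$ meets the exceptional set once, transversely, at a smooth point of $E$ that lies on a component of weight $\mu$.

\begin{lemma}\label{lem:lift}
Let $u_k:\D\to V$ be holomorphic disks converging uniformly to a disk $u$ marked at $y$, and suppose that $u_k(y_k)=q$. Then for large $k$ the disk $u_k$ is marked at $y_k$, and the lifts converge uniformly.
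\end{lemma}
\begin{proof}
We have $y_k\to y$, and $\ord_{y_k}u_k\ge\mu$ because $\mu$ is minimal. So the holomorphic maps $(z-y_k)^{-\mu}\,g\circ u_k$ converge uniformly to $(z-y)^{-\mu}\,g\circ u$, which has no zero.
\end{proof}

\subsection{Inner and outer ends}\label{ss:ends}
Let $\A=\{1/2\le|z|\le1\}$ and $H=H^{5/2}(S^1;\C)$. We write $\Pi_{\ge j}$ and $\Pi_-$ for the projections of $H$ onto the Fourier modes $\ge j$ and $<0$, and $H_{\ge j}$ and $H_-$ for their images. We use two kinds of boundary behavior.

\smallskip\noindent\emph{Inner ends.} Choose a small holomorphic chart $\zeta=(\zeta_1,\dots,\zeta_n)$ of $\widetilde V$, centered at a general point of $E_1$, in which $E=\{\zeta_1=0\}$ and which contains $\{|\zeta_i|\le2\}$. Let $u_*(z)=\pi(z,0,\dots,0)$. A curve has an \emph{inner end} on a collar $\A$ with coordinate $z$ if it maps $\A$ to $V$ and $|u-u_*|\le\sigma$ there. The constant $\sigma$ is so small that $u(\A)$ lies in the chart and avoids $q$. On $|z|=1$ we set
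$$F_\inn(u)=\bigl(\Pi_{\ge1}(\zeta_1\circ u),\ \Pi_{\ge0}(\zeta_2\circ u),\dots,\Pi_{\ge0}(\zeta_n\circ u)\bigr).$$

\smallskip\noindent\emph{Outer ends.} Let $\mathcal P$ be a separable Banach space of smooth Hamiltonian perturbations \cite[\S8.1]{MS} supported in $\{2\le|w|\le3\}\times P_2$. We take it dense among the perturbations supported in the interior of this set. An \emph{outer end} on a collar $\A$ with coordinate $w$ consists of the following. The curve has the form $u=(v,f)\in\widehat P\times\C$ on $\A$, with $|f-w|\le1/4$, and $v$ is extended to $\{|w|\ge1/2\}\cup\{\infty\}$ as a solution of $(\rd v-X_\nu)^{0,1}=0$ for some $\nu\in\mathcal P$. We regard $v$ and $\nu$ as part of the curve, and set
$$F_\out(u)=\bigl(\Pi_{\ge1}f|_{|w|=1},\ \nu\bigr).$$

\smallskip
An end is \emph{strict} if the inequality defining it is strict. An \emph{inner disk} is a curve on $\D$ with an inner end. A \emph{line} is a curve on $\D$ with an outer end. We also use curves on
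$$\Sigma_\delta=\{(z,w)\in\D^2\mid zw=\delta\},\qquad 0<\delta<1/4,$$
with an inner end on the $z$-collar and an outer end on the $w$-collar. In each case $F$ denotes the collection of the maps $F_\inn,F_\out$ that are defined.

\subsection{Estimates and compactness}
\begin{lemma}\label{lem:inner}
If the chart $\zeta$ and then $\sigma$ are small enough, every inner disk lies in $V$. Moreover, it is either clean, or marked with lift contained in the chart.
\end{lemma}
\begin{proof}
On $|z|=3/4$ the disk is $C^1$-close to $u_*$, so by Stokes' theorem its restriction to $|z|\le3/4$ has small area. By the monotonicity lemma it cannot cross a fixed shell in $V^*$, and so it stays in $V$. The maximum principle now gives $|u-u_*|\le\sigma$ on $\D$. The last assertion follows from Lemma \ref{lem:lift} by letting $\sigma\to0$.
\end{proof}

The next proof adapts the classical proof of Rad\'o's theorem.

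\begin{lemma}\label{lem:line}
If $\epsilon$ is small enough, every line with $\|\Pi_{\ge1}f-w\|_H<\epsilon$ and $|\chi(u(0))|\le1/5$ has a strict end.
\end{lemma}
\begin{proof}
The function $\varphi=\chi\circ u$ is continuous, and holomorphic on $O=\{|\varphi|>2\epsilon\}$. By the maximum principle $|\varphi|\le2$. Let $h$ be the harmonic extension of $\varphi|_{\partial\D}$. The function
$$|\varphi-h|-\frac{4\log(2/|\varphi|)}{\log(1/\epsilon)}$$
is subharmonic on $O$ and non-positive on $\partial O$, hence non-positive on $O$. So for each $t>0$, we have $|\varphi-h|\le o(1)$ on $\{|\varphi|\ge t\}$ as $\epsilon\to0$. Applying the maximum principle to $h$ on $\{|\varphi|<t\}$ gives $|\varphi-h|\le2t+o(1)$ there. Thus $\sup|\varphi-h|\to0$, uniformly over all such functions $\varphi$.

Suppose the lemma fails along a sequence $\epsilon\to0$. The non-positive Laurent coefficients of $\varphi$ are controlled by its bound on $|w|=1/2$, so a subsequence of the boundary values converges in $H$. Then $\varphi$ converges uniformly to a harmonic function. The limit is holomorphic on the interior of $\A$, and therefore on $\D$. It equals $w+\text{const}$, with a constant of modulus at most $1/5$. This contradicts $\sup_\A|\varphi-w|=1/4$.
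\end{proof}

\begin{proposition}\label{prop:compact}
Let $u_k$ be a sequence of inner disks, of lines with $u_k(0)$ in a compact set, or of curves on $\Sigma_{\delta_k}$. Suppose that $F(u_k)$ converges.
\begin{enumerate}
\item If the domain is fixed, a subsequence converges uniformly to a curve of the same kind.
\item If $\delta_k\to0$, a subsequence converges to an inner disk $u_1$ and a line $u_2$ with $u_1(0)=u_2(0)$. The images of the necks $\{|z|,|w|\le s\}$ lie in any given neighborhood of this point when $s$ is small and $k$ is large.
\end{enumerate}
The convergence is in $W^{3,2}$ away from the preimage of $\Sing$ and the node.
\end{proposition}
\begin{proof}
The functions $\max(r,2)$ and $\max(|\chi|,2\epsilon)$ are subharmonic along the curves, the first one also along the extension $v$. So the images lie in a compact set. On a collar, the functions $\zeta\circ u_k$ or $f_k$ are bounded and holomorphic. Their prescribed modes converge by assumption, and their other modes are controlled on the inner circle of $\A$. So a subsequence of them converges in $W^{3,2}$ away from that circle. Stokes' theorem now bounds the sum of the $\rd\lambda$-areas of the $u_k$ and the energies of the $v_k$. Since $\widehat P$ is exact, the $v_k$ converge as well.

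Let $\Theta$ be the form obtained by applying $i\partial\bar\partial$ to $\log|g|^2$, cut off outside a neighborhood of each singular point. It extends smoothly to $\widetilde X$, and near $E$ it is the pullback of a Fubini--Study form. So $\pi^*\rd\lambda+t\Theta$ tames $J$ for small $t>0$. By the Poincar\'e--Lelong formula, $\int\tilde u_k^*\Theta$ is a bounded boundary term minus a positive multiple of $\sum_z\ord_zu_k$. The lifts therefore have bounded area, and Gromov compactness \cite{IS} applies to them. Every bubble has zero $\pi^*\rd\lambda$-area by exactness, so every connected union of bubbles is contracted by $\pi$. Projecting to $X$ gives the claims.
\end{proof}

\subsection{Linear theory and orientations}\label{ss:linear}
\begin{lemma}\label{lem:onto}
Consider a real Cauchy--Riemann operator on a bundle over one of our domains, which agrees over the ends with the linearized equation of a curve. If $\nu$ is allowed to vary and no Fourier modes are prescribed, the linearized problem is surjective. Evaluation at an interior point is surjective on its kernel, and $\rd F$ is Fredholm on its kernel.
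\end{lemma}
\begin{proof}
Prescribing $\rd F$ amounts to extending the relevant components holomorphically over the exterior of the unit circle. This is a Cauchy--Riemann problem on a closed surface, so it is Fredholm. It remains to show that an element of the cokernel vanishes. We allow it a simple pole at the evaluation point.

On an inner collar it vanishes, because no boundary condition is imposed there. On an outer collar its $f$-component vanishes for the same reason. If $v$ meets the interior of $P_2$ over $\{2<|w|<3\}$, then varying $\nu$ shows that its $v$-component vanishes on an open set, and hence on the collar. Unique continuation finishes the proof. In the remaining case, the maximum principle shows that $v$ is constant and that the curve lies in a fiber $\{p\}\times\C$ disjoint from $K$. We only use the lemma there for the linearized operator itself, for which it is immediate.
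\end{proof}

Surjectivity also holds, by restriction, after disks are removed from the domain. Consequently the clean curves with strict ends form a Banach manifold. So do the pairs $(u,y)$ with $u$ marked at $y$, as one sees by working with lifts. On both manifolds $F$ is a smooth Fredholm map of even index. We call this the \emph{index} of the curve.

The regular fibers of $F$ are canonically oriented. Indeed, the boundary conditions and the condition at $y$ are complex linear. The antilinear part of the operator has order zero, and scaling it to zero deforms the problem to a complex linear one, as in \cite[\S3.2]{MS}. This deformation is trivial wherever $J$ is integrable.

\section{Curves through singular points}\label{s3}

\subsection{The space of disks in a singularity}
Let $V$ be any of the local models. Let $L=H^{5/2}(S^1,V^*)$, a complex Hilbert manifold, and let $\cD\subset L$ be the set of boundary values of holomorphic disks in $V$.

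\begin{lemma}\label{lem:finite}
Let $\ell:U\to H^N$ be a holomorphic map, defined near $0$ in a closed subspace of $H^n$ which contains $H_-^n$ with finite codimension. Suppose that $\rd\ell(0)$ is multiplication by a pointwise injective matrix $M$ with entries in $H$. Then near $0$ the set $\{\Pi_-\ell=0\}$ is an analytic subset of a finite-dimensional complex submanifold.
\end{lemma}
\begin{proof}
Let $M'$ be a pointwise left inverse of $M$. On $H_-^n$ we have $\Pi_-M'\Pi_-M=1-\Pi_-M'\Pi_{\ge0}M$. The last term is compact, as one sees by approximating $M$ by trigonometric polynomials. So $\Pi_-\rd\ell(0)$ has finite-dimensional kernel and closed range. Project the equation onto this range and apply the implicit function theorem. The remaining equations are holomorphic on the resulting submanifold.
\end{proof}

\begin{proposition}\label{prop:model}
Every $\gamma\in\cD$ is the center of a holomorphic chart $U_-\times U_+\subset H_-^n\times H_{\ge0}^n$ of $L$ with the following properties.
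\begin{enumerate}
\item $\cD=\cD_0\times U_+$, where $\cD_0$ is a finite-dimensional analytic set.
\item The function $z\mapsto\ord_zu$ does not depend on the $U_+$-coordinate of $u\in\cD$.
\item The clean disks in $\cD_0$ form a complex manifold of the form $Z\setminus Z'$, with $Z$ and $Z'$ analytic. The same holds for the marked pairs in $\cD_0\times\operatorname{int}\D$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Cartan's Theorem A, the holomorphic vector fields on $V$ with coefficients in $I$ span the tangent space at each point of $V^*$. Choose $n$ generic ones, $\xi=(\xi_1,\dots,\xi_n)$. They are independent along $\gamma(S^1)$, because dependence has real codimension two. Their flows preserve $V$, the point $0$ and the ideal $I$. The map
$$(f_-,f_+)\longmapsto\exp(f_+\cdot\xi)\bigl(\exp(f_-\cdot\xi)(\gamma)\bigr),$$
defined pointwise on $S^1$, has invertible derivative at $0$. This is our chart.

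The function $f_+$ extends holomorphically over $\D$. So applying $\exp(\pm f_+\cdot\xi)$ takes holomorphic disks to holomorphic disks, and preserves the ideal generated by the $g_k\circ u$. This proves (2) and the product decomposition. A loop in $V$ bounds a disk in $V$ exactly when its negative modes in $\C^N$ vanish. So Lemma \ref{lem:finite} gives (1).

For (3), let $W(u)=\sum_z\ord_zu$. Choose a linear combination $g_0$ of the $g_k$ with no zero on $\gamma(S^1)$. By Weierstrass division, the spaces $\mathcal O(\D)/(g_0\circ u)$ form a holomorphic vector bundle over $\cD_0$. The number $W(u)$ is the corank of the bundle map given by multiplication with the $g_k\circ u$. Hence each set $\{W\ge j\}$ is analytic. The clean locus is $\cD_0\setminus\{W\ge1\}$, and the marked locus is $\{\ord_yu\ge\mu\}\setminus\{W\ge\mu+1\}$. Finally, clean disks and marked pairs form complex Hilbert manifolds, and taking boundary values embeds them in $L$ and $L\times\operatorname{int}\D$. For marked pairs this uses Lemma \ref{lem:lift}. The images are invariant in the $U_+$-direction, so their slices are manifolds.
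\end{proof}

We only need disks that are holomorphic in a neighborhood of $\D$. We cover these by countably many charts centered at such disks. For such a disk, the coordinates $f_\pm$ extend holomorphically across $S^1$, since each determines the other by the implicit function theorem.

Fix one of the charts and one of the pairs $(Z,Z')$. For each irreducible component $C\not\subset Z'$ of $Z$, partition $C\cap Z'$ into countably many connected complex submanifolds. Their dimensions are smaller than $\dim C$. These submanifolds, together with the components of $Z\setminus Z'$, are the \emph{local strata}. We call a local stratum \emph{pointed} if it lies in $\cD_0\times\operatorname{int}\D$.

\subsection{Strata of curves}
Let $\Sigma$ be one of our domains. Choose finitely many disjoint round disks $D_j\subset\Sigma$, with rational centers and radii, away from the collars. Choose local strata $T_j$, at most one of them pointed. The associated \emph{stratum} $\cS$ consists of the curves with strict ends which avoid $\Sing$ outside the interiors of the $D_j$ and satisfy $u|_{D_j}\in T_j\times U_+$. If some $T_j$ is pointed, the point $y$ is part of the data. There are countably many strata on each domain.

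\begin{proposition}\label{prop:strata}
Each stratum $\cS$ is a Banach manifold. Evaluation at an interior point outside the $D_j$ is a submersion on $\cS$. The map $F$ is Fredholm on $\cS$, of index
\begin{equation}\label{eqn:index}
2\sum_j\dim_\C T_j+\ind\mathcal E,
\end{equation}
where $\ind\mathcal E$ is the index of the problem in Lemma \ref{lem:onto} for a bundle $\mathcal E\to\Sigma$. This bundle depends only on the charts and, continuously, on the restriction of $u$ to the complement of the $D_j$.
\end{proposition}
\begin{proof}
Let $\Sigma'=\Sigma\setminus\bigcup\operatorname{int}D_j$. The curves $\Sigma'\to X^\circ$ with strict ends, whose loops on the $\partial D_j$ lie in the given charts, form a Banach manifold. Let $R$ record the $U_-$-coordinates of these loops. Then $\cS$ is the preimage of $\prod T_j$ under $R$, or under $R\times\mathrm{id}$ in the pointed case.

Differentiating the chart in $f_+$ gives a holom orphic frame of $u^*TV^*$ near $\partial D_j$. We use it to glue the trivial bundle over $D_j$, with the operator $\bar\partial$, to $u^*TX^\circ|_{\Sigma'}$. This defines $\mathcal E$, and $\ker\rd R$ is the kernel of the glued operator.

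To realize prescribed negative modes, extend them holomorphically into $\Sigma'$ near $\partial D_j$ and cut off. The error is supported away from the $D_j$, and can be removed by Lemma \ref{lem:onto} applied to $\mathcal E$. So $R$ is a submersion. The remaining assertions also follow from that lemma.
\end{proof}

If all $T_j$ are components of the sets $Z\setminus Z'$, with one pointed disk or none and no other passage through $\Sing$, then $\cS$ is an open subset of one of the manifolds of \S\ref{ss:linear}. In that case \eqref{eqn:index} is the index defined there.

\begin{proposition}\label{prop:drop}
Let $u_k$ be clean curves, or marked curves with their marked points, converging as in Proposition \ref{prop:compact} to a limit with strict ends. After passing to a subsequence they have a common index $i$, and the following holds.
\begin{enumerate}
\item Suppose the domain is fixed. Then either the limit is again clean, respectively marked, of index $i$, or it lies in a stratum of index at most $i-2$.
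\item Suppose $\delta_k\to0$ and the node maps to $X^\circ$. Then $u_1$ and $u_2$ lie in strata with indices satisfying $i_1+i_2-2n\le i$. Equality holds if the pair is clean, respectively marked at one point and otherwise clean. If not, then $i_1+i_2-2n\le i-2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose disks $D_j$, avoiding the node, each containing exactly one preimage of $\Sing$ under the limit. For large $k$, the restriction $u_k|_{D_j}$ lies in a fixed chart and in $(Z\setminus Z')\times U_+$. Only finitely many components of $Z$ pass through the limit, so we may assume that these restrictions lie over one component $C_j$. Then $i$ is given by \eqref{eqn:index} with $C_j$ in place of $T_j$.

The limit lies over $C_j$ as well. If it lies over $C_j\cap Z'$, then its local stratum has smaller dimension. For a fixed domain, the bundles $\mathcal E$ of $u_k$ and of the limit are isomorphic. In case (2), the bundle of $u_k$ is obtained by gluing those of $u_1$ and $u_2$ at the node. By Riemann--Roch, its index is the sum of their indices minus $2n$.
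\end{proof}

\subsection{Generic data}\label{ss:generic}
We use the values $\delta=1/k$ for large integers $k$. For a marked point $y$, we write $\arg y$ for $\arg z(y)$ on inner disks and on $\Sigma_\delta$, and for $-\arg w(y)$ on lines. Consider the following Banach manifolds:
\begin{enumerate}
\item all strata of inner disks, of lines, and of curves on the $\Sigma_\delta$;
\item the fiber products $\{u_1(0)=u_2(0)\in V^*\}$ of a stratum of inner disks with a stratum of lines, at most one of them pointed, for which $0$ is outside the disks $D_j$.
\end{enumerate}
By the Sard--Smale theorem we can choose $a=(a_\inn,a_\out)$ and an angle $\theta$ with the following properties. On each of these manifolds $a$ is a regular value of $F$. On the pointed ones, away from $y=0$, the pair $(a,\theta)$ is a regular value of $(F,\arg y)$. We take $a_\inn=(a^1,\dots,a^n)$ close to $(z,0,\dots,0)$, and $a_\out$ so close to $(w,0)$ that Lemma \ref{lem:line} applies.

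\emph{From now on all curves satisfy $F=a$.} A stratum of index $i$ then gives a manifold of dimension $i$. If it is pointed and we impose $\arg y=\theta$, it gives a manifold of dimension $i-1$.

\section{Proof of Theorem \ref{thm:main}}\label{s4}
We first describe the two families that will be glued.

\begin{proposition}\label{prop:one}
On the connected manifold $\Omega=\{x\in X^\circ\mid|\chi(x)|<1/5\}$, the evaluation $u\mapsto u(0)$ on clean lines of index $2n$ has degree one.
\end{proposition}
\begin{proof}
Lines with $u(0)\in\Omega$ have strict ends by Lemma \ref{lem:line}. By Propositions \ref{prop:compact} and \ref{prop:drop}, the evaluation is proper over the complement of a closed set covered by countably many smooth images of manifolds of dimension at most $2n-2$. So it has a well-defined degree.

Let $x$ be near a point $(p,0)$ with $r(p)>2$. For a line with $u(0)=x$, the subharmonic function $\max(r,2)$ is defined on the whole sphere, so it is constant. Hence $v$ is constant, and $f$ is determined by its positive modes and by $f(0)$. There is therefore exactly one such line. It is clean, regular, of index $2n$, and positively oriented.
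\end{proof}

By Lemma \ref{lem:inner}, an inner disk that meets $q$ is one of the disks
$$\gamma_y(z)=\pi\bigl(a^1(z)-a^1(y),\ a^2(z),\dots,a^n(z)\bigr),$$
which is marked at $y$. In particular $\gamma_0$ is the only inner disk with $u(0)=q$, and its end is strict. By Proposition \ref{prop:compact}, there is $\eta_0>0$ such that every inner disk with $|u(0)|\le\eta_0$ has a strict end. Here $|\cdot|$ is the norm of $\C^N$. Put $V_0=V\cap\{|x|<\eta_0\}$. For small $\eta_0$ this space is irreducible, and $V_0^*=V_0\setminus\{0\}$ is homotopy equivalent to $Y$.

\begin{proposition}\label{prop:S}
The inner disks with $u(0)\in V_0$ form a finite-dimensional complex space $S$. The map $S\times\operatorname{int}\D\to V$, $(u,z)\mapsto u(z)$, is holomorphic, and $\ev(u)=u(0)$ is a finite map $S\to V_0$.
\end{proposition}
\begin{proof}
The loops with $F_\inn=a_\inn$ are parametrized by the remaining modes of $\zeta\circ u$, that is, by $H_-^n\oplus\C$. Since $\rd\pi$ is injective along these loops, Lemma \ref{lem:finite} shows that $S$ is analytic. The value $u(z)$ is given by the Cauchy integral, so it is holomorphic. The map $\ev$ is proper by Proposition \ref{prop:compact}. Its fibers are compact analytic sets whose points are separated by holomorphic functions, so they are finite.
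\end{proof}

The clean disks form an open submanifold of $S$, whose complement is the analytic set of the disks $\gamma_y$. Let $S_c$ be the union of its components of complex dimension $c$, so that $c\le n$. Its canonical orientation is the complex one. The closure $\overline S_c$ is analytic, and
$$A_c=\ev_*[\overline S_c]$$
is an analytic cycle of dimension $c$ in $V_0$. For $c\ge1$ and small generic $\eta$, the pseudocycle $S_c\cap\{|\ev|=\eta\}$ represents the class $[\partial A_c]\in H_{2c-1}(Y;\Z)$ of the link of $A_c$. In the top dimension,
\begin{equation}\label{eqn:top}
[\partial A_n]=d\,[Y],
\end{equation}
where $d\ge0$ is the degree of $\overline S_n\to V_0$.

For $1\le c\le n$, let $\cK_c$ be the manifold of marked lines $(u,y)$ of index $2(n-c)+2$ with $\arg y=\theta$ and $u(0)\in V_0^*$. It is oriented and has dimension $2(n-c)+1$. Consider a sequence in $\cK_c$ for which $u(0)$ converges in $V_0^*$. The marked points stay away from $0$ and from the collar, because they map to $q$. By Propositions \ref{prop:compact} and \ref{prop:drop}, the evaluation $u\mapsto u(0)$ is therefore a locally finite pseudocycle in $V_0^*$. Intersection with it defines a homomorphism
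$$\Lambda_c:H_{2c-1}(Y;\Z)\to\Z,$$
see \cite[\S6.5]{MS} and \cite{Zinger}.

\begin{proposition}\label{prop:identity}
There are signs $\varepsilon_c$ such that
\begin{equation}\label{eqn:main}
\sum_{c=1}^n\varepsilon_c\,\Lambda_c([\partial A_c])=1 .
\end{equation}
\end{proposition}
\begin{proof}
For a curve with an inner end, let $x(u)\in\C^N$ be the mean of $u$ over $|z|=1$. For an inner disk this is $u(0)$. The function $t\mapsto|\gamma_{te^{i\theta}}(0)|^2$ is real analytic with an isolated zero at $t=0$, so it has positive derivative for small $t>0$. Choose $0<\eta<\eta_0$ so small that there is exactly one inner disk $\gamma_y$ with $\arg y=\theta$ and $|\gamma_y(0)|=\eta$, and that no point of $S_0$ has $|\ev|=\eta$. We also require $\eta$ to be a regular value of $|x(u)|$ on all the finite-dimensional manifolds of \S\ref{ss:generic} that involve an inner end. Define
$$\cM_\delta=\bigl\{(u,y)\ \big|\ u:\Sigma_\delta\to X\text{ is marked at }y\text{ and has index }2,\ \arg y=\theta,\ |x(u)|\le\eta\bigr\}.$$

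\smallskip\noindent\emph{Step 1: $\cM_\delta$ is compact for small $\delta$.}
Let $(u_1,u_2)$ be a limit of curves on $\Sigma_\delta$ with $|x(u)|\le\eta$ as $\delta\to0$. Then $u_1(0)=u_2(0)$ is the limit of $x(u)$. So $u_1$ is strict by the choice of $\eta_0$, and $u_2$ is strict by Lemma \ref{lem:line}. Hence, for small $\delta$, all curves on $\Sigma_\delta$ with $|x(u)|\le\eta$ have strict ends.

Fix such a $\delta$. A marked point never lies in a collar. A limit of a sequence in $\cM_\delta$ that is not marked would lie in a pointed stratum of index at most $0$, by Proposition \ref{prop:drop}. With $\arg y=\theta$ imposed, such a stratum is empty. If the limit is marked, the lifts converge by Lemma \ref{lem:lift}. So $\cM_\delta$ is a compact oriented $1$-manifold, with boundary $\{|x(u)|=\eta\}$.

\smallskip\noindent\emph{Step 2: limits of boundary points.}
Let $\delta\to0$ along a sequence of boundary points. The node of the limit maps to a point of norm $\eta$, which lies in $V^*$. So the marked point does not enter the neck, and it converges to a non-zero point of $u_1$ or of $u_2$. A fiber product with $i_1+i_2-2n\le0$ is empty once $\arg y=\theta$ is imposed. By Proposition \ref{prop:drop}, the limit is therefore of one of two types:
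\begin{enumerate}
\item[(I)] $u_1=\gamma_y$ is marked, and $u_2$ is a clean line of index $2n$;
\item[(II)] $u_1\in S_c$ is clean, and $u_2\in\cK_c$, for some $c$.
\end{enumerate}
In both cases $u_1(0)=u_2(0)$ has norm $\eta$. By our generic choices these configurations are cut out transversely. The same compactness and dimension argument shows that they form a finite set.

\smallskip\noindent\emph{Step 3: gluing.}
We glue through Laurent coefficients, as in \cite{RRS}. Fix one configuration, and choose holomorphic coordinates on a ball in $V^*$ around the image of the node. Choose $s$ so that $u_1$ and $u_2$ map the disks of radius $s$ into this ball. Consider pairs of curves on $\{s\le|z|\le1\}$ and $\{s\le|w|\le1\}$ close to $u_1$ and $u_2$. Expand them on the inner circles as $\sum\alpha_kz^k$ and $\sum\beta_kw^k$. Such a pair extends to a curve on $\Sigma_\delta$ with neck in the ball exactly when
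\begin{equation}\label{eqn:match}
\alpha_{-k}=\delta^k\beta_k\quad(k\ge0),\qquad\beta_{-k}=\delta^k\alpha_k\quad(k\ge1).
\end{equation}
The extension stays in the ball by the maximum principle.

For $|\delta|<s^2/2$, these equations depend smoothly on $\delta$ as equations in $H^{5/2}$. At $\delta=0$ they say that the pair extends over the two disks with the same value at the centers. Together with $F=a$, $\arg y=\theta$ and $|x(u)|=\eta$, they have an invertible linearization at our configuration. The implicit function theorem gives exactly one nearby solution for each small $\delta$. By Step 2, these solutions account for all of $\partial\cM_\delta$.

The homotopy of \S\ref{ss:linear} does not change the operator on the neck. Along it, the kernel and cokernel of the cut problem are identified with those of the uncut problem by summing Laurent series. At the complex linear end, this identification is complex linear. The same holds at $\delta=0$. So gluing is compatible with the canonical orientations, up to a sign depending only on the dimensions of the two factors.

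\smallskip\noindent\emph{Step 4: the count.}
In type (I), the disk $\gamma_y$ is unique. The line is any clean line of index $2n$ with $u_2(0)=\gamma_y(0)$. By our generic choices, this point is a regular value of the evaluation in Proposition \ref{prop:one}, and is not in the image of a stratum of smaller index. So type (I) contributes $\pm1$.

In type (II), we count the intersections of $\cK_c$ with $S_c\cap\{|\ev|=\eta\}$. Neither pseudocycle meets the limit set of the other, and their limit sets are disjoint, because the corresponding fiber products have negative dimension. So type (II) contributes $\sum_c\pm\Lambda_c([\partial A_c])$. The signed count of $\partial\cM_\delta$ is zero, which gives \eqref{eqn:main}.
\end{proof}

\begin{proposition}\label{prop:smooth}
If $d=1$, then $V$ is smooth at $0$.
\end{proposition}
\begin{proof}
The normalization of $\overline S_n$ maps finitely and bimeromorphically onto the normal space $V_0$, so it is isomorphic to $V_0$. We obtain a holomorphic map $\Phi:V_0\times\operatorname{int}\D\to V$ with $\Phi(x,0)=x$ and $\Phi(0,t)=\gamma_0(t)$.

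Write $\Phi(x,t)=x+tG(x,t)$, and extend $G$ holomorphically to a neighborhood of the origin in $\C^N\times\C$. For small $t\ne0$, the map $x\mapsto x+tG(x,t)$ is biholomorphic near $0\in\C^N$. It sends the germ $(V,0)$ into the germ $(V,\gamma_0(t))$. The latter is smooth of dimension $n$, since $\gamma_0(t)\ne0$. A subgerm of dimension $n$ of a smooth germ of dimension $n$ is the whole germ. So $(V,0)$ is smooth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $U\subset\widetilde V$ be the compact neighborhood of $E$ bounded by $Y$. We use the following consequence of the decomposition theorem \cite{GM}, \cite[\S6.2]{PS}: for a resolution of an isolated singularity of dimension $n$, the map $H_k(Y;\Q)\to H_k(U;\Q)$ is injective for $k\le n-1$. The link of an analytic germ of dimension $c$ bounds its strict transform in $U$. So its class in $H_{2c-1}(Y;\Z)$ is torsion whenever $c\le n/2$.

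Suppose that the second alternative fails. Then $[\partial A_c]$ is torsion for every $c<n$, and so $\Lambda_c([\partial A_c])=0$. Now \eqref{eqn:top} and \eqref{eqn:main} give
$$d\cdot\Lambda_n([Y])=\pm1 .$$
Hence $d=1$, and $V$ is smooth at $0$ by Proposition \ref{prop:smooth}. The last assertion of the theorem follows from Poincar\'e duality, $H_{2c-1}(Y)\cong H^{2(n-c)}(Y)$, since $0<2(n-c)<n$ in the second alternative.
\end{proof}

\section{Applications}\label{s5}
\begin{proof}[Proof of Theorem \ref{thm:stein}]
With $\lambda=-\rd\phi\circ J$, the space $W$ is a singular filling of $\partial(P\times\D)$ for $P$ a ball. The coorientation causes no difficulty, because complex conjugation reverses it on the standard sphere. A smooth $W$ is a ball by \cite{McDuff}, so (1) implies (2).

Assume (2). Remove open conical neighborhoods of the singular points from $W$. This gives a cobordism $C$ from the union $\partial_-C$ of their links to the sphere $\partial W$. A Stein space of dimension $n$ has the homotopy type of a complex of dimension at most $n$ \cite{Hamm}. So for $k<n$ we have, with rational coefficients,
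$$H_k(C,\partial W)\cong H^{2n-k}(C,\partial_-C)\cong H^{2n-k}(W,\Sing)=0 .$$
Hence $H_{2j}(C)=0$ for $0<2j<n$. It follows that $H_{2j+1}(W)\cong H_{2j+1}(C,\partial_-C)$ surjects onto $H_{2j}(\partial_-C)$. This proves (3).

Assume (3). By Theorem \ref{thm:main}, a singular point cannot have a link with $b_{2j}=0$ for all $0<2j<n$. So all singular points are complete intersections. Then $W$ is smooth by \cite[\S4]{FHYZ}, which is the statement that (1) holds when all singularities are isolated complete intersections.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:emb}]
Suppose that $Y\subset\widehat P\times\C$ is an exact contact hypersurface. That is, after changing the Liouville form by a compactly supported exact form, it restricts to a contact form $\alpha$ for $\xi$. Since $H_{2n-1}(\widehat P\times\C;\Z/2)=0$, the hypersurface bounds a compact domain. By Stokes' theorem the Liouville vector field points out of this domain.

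Let $(V,0)\subset\C^N$ be the singularity. Replacing $V$ by its complex conjugate if necessary, we may assume that the coorientations agree. The backward Liouville flow of the standard primitive identifies a punctured neighborhood of $0$ in $V$ with the negative half of the symplectization of $Y$. After multiplying this primitive by a large constant, we find a neighborhood of $0$ whose boundary is strictly contactomorphic to $(Y,\alpha)$. Replace the compact domain by this neighborhood, and truncate far away. The result is a singular filling of $\partial(P\times\D)$ containing $(V,0)$, which contradicts Theorem \ref{thm:main}.

A subcritical filling gives an exact contact embedding into some $\widehat P\times\C$ by \cite[\S14.4]{CE}. If $b_1(Y)=0$, a Liouville form defined near $Y$ differs from the global one by an exact form. So every contact embedding is then exact.
\end{proof}

\begin{example}\label{ex:sharp}
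Let $n/2<c<n$, and let $D\subset\CP^c\times\CP^{n-c}$ be a smooth divisor of bidegree $(1,1)$. This Segre variety has positive dual defect, so the complement of $D$ is a subcritical Stein manifold \cite{BJ}. Its contact boundary is the prequantization bundle $Y$ of $\mathcal O(1,1)|_D$, which is also the link of the normal cone
$$V=\operatorname{Spec}\bigoplus_{k\ge0}H^0(D,\mathcal O(k,k)).$$
So a neighborhood of the vertex is a singular filling of a manifold of the form $\partial(P\times\D)$.

The divisor $D$ is a $\CP^{c-1}$-bundle over $\CP^{n-c}$, and $Y$ is an $S^{2c-1}$-bundle over $\CP^{n-c}$. The Euler class vanishes because $c>n-c$, so the fiber has infinite order in homology. This fiber is the link of a linear subspace $\C^c\subset V$. Thus the vertex is singular, and the second alternative of Theorem \ref{thm:main} occurs with the given $c$.

In particular, an argument that excludes the second alternative for the standard sphere has to use a property of the sphere that other subcritical boundaries do not share.
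\end{example}

\begin{thebibliography}{FHYZ}
\bibitem[BJ]{BJ} P. Biran and Y. Jerby, \emph{The symplectic topology of projective manifolds with small dual}, Int. Math. Res. Not. (2013).
\bibitem[CE]{CE} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and back}, AMS Colloquium Publications 59, 2012.
\bibitem[dFT]{dFT} T. de Fernex and Y.-C. Tu, \emph{Towards a link theoretic characterization of smoothness}, arXiv:1608.08510.
\bibitem[Dr]{Drinfeld} V. Drinfeld, \emph{On the Grinberg--Kazhdan formal arc theorem}, arXiv:math/0203263.
\bibitem[FHYZ]{FHYZ} H. Fang, X. Huang, W. Yin and Z. Zhou, \emph{Bounding smooth Levi-flat hypersurfaces in a Stein manifold}, arXiv:2409.08470.
\bibitem[GM]{GM} M. Goresky and R. MacPherson, \emph{On the topology of complex algebraic maps}, Lecture Notes in Math. 961, Springer, 1982.
\bibitem[GK]{GK} M. Grinberg and D. Kazhdan, \emph{Versal deformations of formal arcs}, Geom. Funct. Anal. 10 (2000).
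\bibitem[Ha]{Hamm} H. Hamm, \emph{Zum Homotopietyp Steinscher R\"aume}, J. Reine Angew. Math. 338 (1983).
\bibitem[Hi]{Hironaka} H. Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero I, II}, Ann. of Math. 79 (1964).
\bibitem[IS]{IS} S. Ivashkovich and V. Shevchishin, \emph{Gromov compactness theorem for $J$-complex curves with boundary}, Int. Math. Res. Not. (2000).
\bibitem[KN]{KN} J. Koll\'ar and A. N\'emethi, \emph{Holomorphic arcs on singularities}, Invent. Math. 200 (2015).
\bibitem[La]{Landi} A. Landi, \emph{Minimal log discrepancies are lower semicontinuous and bounded}, arXiv:2611.30971.
\bibitem[MT]{MT} T. Mark and B. Tosun, \emph{On contact type hypersurfaces in $4$-space}, Invent. Math. 228 (2022).
\bibitem[McD]{McDuff} D. McDuff, \emph{Symplectic manifolds with contact type boundaries}, Invent. Math. 103 (1991).
\bibitem[MS]{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., AMS Colloquium Publications 52, 2012.
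\bibitem[McL]{McLean} M. McLean, \emph{Reeb orbits and the minimal discrepancy of an isolated singularity}, Invent. Math. 204 (2016).
\bibitem[Mu]{Mumford} D. Mumford, \emph{The topology of normal singularities of an algebraic surface and a criterion for simplicity}, Publ. Math. IH\'ES 9 (1961).
\bibitem[OV]{OV} A. Oancea and C. Viterbo, \emph{On the topology of fillings of contact manifolds and applications}, Comment. Math. Helv. 87 (2012).
\bibitem[PS]{PS} C. Peters and J. Steenbrink, \emph{Mixed Hodge structures}, Springer, 2008.
\bibitem[RRS]{RRS} J. Robbin, Y. Ruan and D. Salamon, \emph{The moduli space of regular stable maps}, Math. Z. 259 (2008).
\bibitem[Zh]{Zhou} Z. Zhou, \emph{On the intersection form of fillings}, arXiv:2208.07018.
\bibitem[Zi]{Zinger} A. Zinger, \emph{Pseudocycles and integral homology}, Trans. Amer. Math. Soc. 360 (2008).
\end{thebibliography}
\end{document}
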